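\documentclass[12pt]{amsart}

\usepackage{a4,amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}

\newcommand{\A}{{\mathbf A}}
\newcommand{\B}{{\mathbf B}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\Lv}{{\mathbf L}}
\newcommand{\Pu}{{\mathbf P}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\U}{{\mathbf U}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pP}{{\mathcal P}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\El}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\stp}{{\dashv}}
\newcommand{\dg}{{\dagger}}
\newcommand{\setsuchthat}{\ : \ }

\begin{document}

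\title{The Hopf property in direct products of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the direct product of two finitely presented hopfian groups need not be hopfian. More precisely, for every $k\geq 2$ we construct finitely presented groups $\G_1,\dots,\G_k$ such that $\G_1^{m_1}\times\dots\times\G_k^{m_k}$ is hopfian if and only if some $m_i$ is zero. It follows that no algorithm decides whether the direct product of two finitely presented hopfian groups is hopfian. We also obtain finitely presented counterexamples among rings. The groups are Steinberg groups over finitely presented rings whose simple quotients are parametrised by the points of a subshift.
\end{abstract}

\maketitle

\section{Introduction: hopficity and direct products}
\label{secIntro}

An algebraic structure is \emph{hopfian} if each of its surjective endomorphisms is injective. Mayr and Ru\v{s}kuc \cite{MR} study when a finiteness property passes between a direct product and its factors. They begin by listing properties for which this works in both directions for groups, and they single out hopficity as an exception. Direct factors of a hopfian group are clearly hopfian. But Corner \cite{Corner} found two hopfian torsion-free abelian groups whose direct product is not hopfian.

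Corner's groups have infinite rank, whereas the Hopf property is mainly studied for finitely generated and finitely presented groups. This leaves the following question:
\begin{quotation}
\it
Is the direct product of two finitely presented hopfian groups hopfian?
\end{quotation}
There is classical evidence in favour:
\begin{itemize}
\item
the answer is yes for residually finite groups, since finitely generated residually finite groups are hopfian by a theorem of Mal'cev;
\item
Hirshon proved that $\A\times\B$ is hopfian when $\A$ is hopfian and $\B$ is finite, and under many other hypotheses \cite{Hi69,Hi70,Hi78};
\item
the \emph{free} product of two finitely generated hopfian groups is always hopfian, by a theorem of Dey and Neumann \cite{DN}.
\end{itemize}
On the other hand, Tyrer Jones \cite{TJ} showed that a non-trivial finitely generated group can be isomorphic to its own direct square. The analogous question for wreath products is tied to Kaplansky's direct finiteness problem \cite{BFF}.

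We answer the question in the negative. As far as we know, these are the first finitely presented counterexamples.

\begin{thm}
\label{th:main}
For every $k\geq 2$ there exist finitely presented groups $\G_1,\dots,\G_k$, with Kazhdan's property $(T)$, such that for all $m_1,\dots,m_k\geq 0$
\[
\G_1^{m_1}\times\dots\times\G_k^{m_k}\text{ is hopfian}\quad\Longleftrightarrow\quad m_i=0\text{ for some } i.
\]
The group $\G_1\times\dots\times\G_k$ is isomorphic to a proper direct factor of itself.
\end{thm}

For $k=2$, all finite powers of $\G_1$ and of $\G_2$ are hopfian, and $\G_1\times\G_2$ is not. We also deduce:
\begin{itemize}
\item
inheritance by direct factors is the only constraint on which subproducts of a finite family of finitely presented groups are hopfian (Corollary~\ref{cor:pattern});
\item
preservation fails for finitely presented rings, monoids and semigroups too (Corollary~\ref{cor:rings});
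\item
it is undecidable whether the direct product of two finitely presented hopfian groups is hopfian (Corollary~\ref{cor:undec}).
\end{itemize}

Here is the idea. We build a group with a sequence of isomorphic quasisimple direct factors, indexed by $0,1,2,\dots$, and a surjective endomorphism that kills the first factor and shifts the others. We cut the index set into rapidly growing blocks and deal the blocks out to $\G_1,\dots,\G_k$ in turn. If one $\G_i$ is left out, the remaining indices have enormous gaps. A word length estimate shows that no surjective endomorphism can move a factor across a sufficiently late gap, and this forces injectivity.

The main difficulty is to achieve this with finitely many relations while keeping control of all the maximal normal subgroups and of their intersection. We do it first for rings (Theorem~\ref{th:ring}), and then pass to Steinberg groups. Several of the ingredients have precedents. Replacing a recursively enumerable set of relations by a finite one goes back to Higman \cite{Higman}. We use Leavitt algebras \cite{Leavitt} and their modules of infinite words \cite{Chen}, the realisation of the shift on two stacks as in Brin's group $2V$ \cite{Brin}, and Bennett's history tape \cite{Bennett}. That power series can be adjoined to a Leavitt algebra without losing simplicity is an idea of Ara, Goodearl and Pardo \cite{AGP}. Steinberg groups over the binary Leavitt algebra itself were recently studied by Khanh \cite{Khanh}. Apart from standard facts, the external results that we use are listed in Theorem~\ref{th:known}.

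Throughout, rings are associative with $1$, simple rings are non-zero, and $\F$ is the field with two elements. Algebras, spans and tensor products are over $\F$. A \emph{polynomial} is a non-commutative polynomial in the generators of the algebra under discussion. An element has \emph{degree at most $\ell$} if it is represented by a polynomial of degree at most $\ell$; we always take $\ell\geq1$. In groups, $[g,h]=ghg^{-1}h^{-1}$.

Let $Y$ be a finite alphabet. The \emph{shift} $t$ on $Y^\Z$ is given by $(tx)_m=x_{m+1}$. For $x\in Y^\Z$ put
\[
x^+=x_0x_1x_2\cdots,\qquad x^-=x_{-1}x_{-2}x_{-3}\cdots.
\]
Two points of $Y^\Z$ are \emph{$\ell$-close} if they agree on $[-\ell,\ell)$. Two one-sided infinite words are \emph{tail equivalent} if they become equal after deleting finite prefixes, possibly of different lengths.

\section{A subshift}
\label{secshift}

Fix $k\geq2$, and define
\[
n_0=0,\qquad n_{j+1}=4^{4^{4^{n_j}}}.
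\]
Give the integers in the \emph{block} $[n_j,n_{j+1})$ the \emph{colour} $i\in\{1,\dots,k\}$ with $i\equiv j+1 \pmod k$. Give the negative integers the colour $0$.

To avoid periodicity we add a second track. For $m\geq0$ let $\theta_m=\theta_{-m-1}\in\{0,1\}$ be the parity of the binary digit sum of $m$. Let $\Theta$ be the set of bi-infinite words all of whose finite subwords occur in the Thue--Morse word $\theta_0\theta_1\cdots$. The following facts are standard consequences of the substitution $0\mapsto01$, $1\mapsto10$ that generates this word (cf.\ \cite[Chapter 2]{Lothaire}).
\begin{itemize}
\item
We have $\theta\in\Theta$. The set of finite subwords of $\theta$ is decidable, and each of them occurs in every sufficiently long subword.
\item
Every element of $\Theta$ splits uniquely into pairs $01$ and $10$. Replacing each pair by its first letter gives another element of $\Theta$, its \emph{derived word}.
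\item
Any five consecutive letters contain $00$ or $11$, and hence determine the splitting.
\end{itemize}

Let $Y=\{0,1\}\times\{0,\dots,k\}$, and define $\xi\in Y^\Z$ by $\xi_m=(\theta_m,\text{colour of }m)$. Let $\Omega$ be the closure of $\{t^n\xi\setsuchthat n\in\Z\}$. Let $\Omega_i$ be the clopen set of points of $\Omega$ with colour $i$ at position $0$. The point $\xi$ is isolated, since it is the only point of $\Omega$ with colour $0$ at position $-1$ and a non-zero colour at position $0$. Moreover, for $\Omega_+=\Omega_1\cup\dots\cup\Omega_k$ we have
\begin{equation}
\label{eq:compress}
t(\Omega_+)=\Omega_+\setminus\{\xi\}.
\end{equation}

\begin{lem}
\label{le:shift}
The subshift $\Omega$ has the following properties.
\begin{enumerate}
\item\label{it:dec}
The set of finite words occurring in points of $\Omega$ is decidable.
\item\label{it:aper}
For $x\in\Omega$, neither $x^+$ nor $x^-$ is eventually periodic.
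\item\label{it:tail}
Let $x,y\in\Omega$. If $y^+$ is tail equivalent to $x^+$, and $y^-$ to $x^-$, then $y=t^nx$ for some $n\in\Z$.
\item\label{it:close}
Let $j\geq1$ and $x\in\Omega_+\setminus\{t^n\xi\setsuchthat 0\leq n<n_j\}$. Then some $y\in\Omega\setminus\{x\}$ is $n_j/4$-close to $x$.
\end{enumerate}
\end{lem}

\begin{proof}
If $n$ is a power of $4$, then $\theta_{n+m}=\theta_m$ for $-n\leq m<0$, and $\theta_{n+m}=1-\theta_m$ for $0\leq m<n$. Hence
\begin{equation}
\label{eq:repeat}
t^{n_j}\xi\text{ and }t^{n_{j+k}}\xi\text{ are $n_j/2$-close for all }j\geq1.
\end{equation}

For \eqref{it:dec}, a word of a single colour occurs in $\xi$ if and only if its first track occurs in $\theta$. Any other word can occur only across some $n_j$. By \eqref{eq:repeat} it suffices to inspect a finite, computable set of values of $j$.

For \eqref{it:aper}, suppose that a tail of an element of $\Theta$ has period $p$. Then $p$ is even, because the splitting is determined locally, and a tail of the derived word has period $p/2$. Iterating gives $p=0$.

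For \eqref{it:tail}, note that by \eqref{eq:repeat} every point of $\Omega$ is a shift of $\xi$, or a shift of one of the $k$ limits of $t^{n_j}\xi$ along residue classes of $j$ modulo $k$, or has a single colour. The colours of the two tails distinguish these cases, and also distinguish the $k$ limits from each other. So it remains to prove the assertion for $x,y\in\Theta$. After shifting $y$, we have $y_m=x_m$ for $m\ll0$ and $y_m=x_{m+p}$ for $m\gg0$. The splittings of $x$ and $y$ then coincide, $p$ is even, and the derived words satisfy the same conditions with $p/2$. Hence $p=0$. Now $x$ and $y$ differ in finitely many places, and their derived words differ in exactly half as many. Iterating gives $x=y$.

Item \eqref{it:close} is clear if $x$ is not a shift of $\xi$. Let $x=t^n\xi$ with $n\geq n_j$. If $n$ is within $n_j/4$ of some $n_{j'}$ with $j'\geq j$, use \eqref{eq:repeat}. Otherwise the relevant subword of $\xi$ has a single colour, and so it occurs again in a later block.
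\end{proof}

\section{Stack algebras}
\label{secstack}

For a finite alphabet $A$ with at least two letters, the \emph{Leavitt algebra} $\Lv(A)$ has generators $a,a^*$ ($a\in A$) and relations
\begin{equation}
\label{eq:leavitt}
a^*a=1,\qquad a^*b=0\quad(a\neq b),\qquad \sum_{a\in A}aa^*=1.
\end{equation}
We write $(a_1\cdots a_m)^*=a_m^*\cdots a_1^*$. This algebra acts on the span of the infinite words over $A$, which we view as the contents of a stack. The element $a$ pushes the letter $a$ onto the front, and $a^*$ removes it, giving $0$ if it is not there.

Let $z$ be an infinite word over $A$ that is not eventually periodic. Define $\Pu(z)$ by adjoining to $\Lv(A)$ generators $s,\omega$ with relations
\begin{gather}
\omega a=\omega\quad(a\in A),\qquad \omega s=1,\label{eq:omega}\\
vv^*s=s\quad\text{for every prefix $v$ of $z$.}\label{eq:prefix}
\end{gather}
This algebra is non-zero. Indeed, it acts on the span of the sequences $(y_1,y_2,\dots)$ of words tail equivalent to $z$: the algebra $\Lv(A)$ acts on $y_1$, the element $s$ inserts $z$ as a new first entry, and $\omega$ deletes the first entry.

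If $z=vz'$ and $y=uz'$, put $[y]=uv^*s$, and call $|u|-|v|$ the \emph{offset} of $y$. The offset is well defined because $z$ is not eventually periodic, and then $[y]$ is well defined by \eqref{eq:prefix}. We have
\[
a[y]=[ay],\qquad a^*[ay]=[y],\qquad a^*[by]=0\quad(a\neq b),\qquad \omega[y]=1.
\]
Let $M$ be the span of the elements $[y]$. Let $T$ be the span of all products of elements $\omega v^*$, including the empty product.

A \emph{stack algebra} is a tensor product of finitely many algebras of the forms $\Lv(A)$ and $\Pu(z)$. Its \emph{constant generators} are the generators other than the elements $s$, and the polynomials in them are its \emph{constants}.

\begin{lem}
\label{le:stack}
Let $\C$ be a stack algebra.
\begin{enumerate}
\item\label{it:sep}
Let $\lambda$ be a linear functional on a finite-dimensional subspace $V$ of $\C$. There are finitely many constants $p_\alpha$ and elements $q_\alpha$ such that $\sum_\alpha p_\alpha cq_\alpha=\lambda(c)1$ for all $c\in V$. In particular, $\C$ is simple.
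\item\label{it:split}
As a left $\Lv(A)$-module, $\Pu(z)=M\Pu(z)\oplus \Lv(A)T$. Multiplication $\Lv(A)\otimes T\to\Lv(A)T$ is bijective. The elements $v^*$ of $\Lv(A)$ are linearly independent.
\item\label{it:local}
Let $\C'$ be obtained from $\C$ by replacing each factor $\Pu(z)$ by some $\Pu(z')$, where $z$ and $z'$ have the same first $\ell$ letters. Then the same polynomials of degree at most $\ell$ vanish in $\C$ and in $\C'$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a monomial in the generators of $\Pu(z)$. Repeatedly simplify its subwords $a^*b$ and $\omega a$, replace $v^*s$ by $0$ if $v$ is not a prefix of $z$, and delete $\omega v^*s$ if it is. This does not increase the length. It results in $0$ or in a \emph{reduced monomial}
\begin{equation}
\label{eq:reduced}
\mu=[y_1]\cdots[y_e]\cdot uv_{f+1}^*\cdot(\omega v_f^*)\cdots(\omega v_1^*)\qquad(e,f\geq0).
\end{equation}
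Say that $\mu$ has \emph{level} $n$ if all $v_i$ have length $n$. We have the refinement identities
\[
uv^*=\sum_a (ua)(va)^*,\qquad \omega v^*=\sum_a\omega(va)^*.
\]
So for all large $n$, a given finite subset of $\Pu(z)$ lies in the span of a finite set $\Sigma$ of formally distinct reduced monomials of level $n$. We show that for each $\mu\in\Sigma$ there are a constant $p$ and an element $q$ with
\begin{equation}
\label{eq:separate}
p\mu q=1,\qquad p\mu'q=0\quad(\mu'\in\Sigma\setminus\{\mu\}).
\end{equation}

Write $\mu$ as in \eqref{eq:reduced}, and use primes for the data of $\mu'\in\Sigma$. Choose $N$ greater than $n$ and than all $|u'|$ and $f'+1$. Extend $v_1,\dots,v_{f+1}$ to a list $v_1,\dots,v_N$ of words of length $n$. Choose $z_1,\dots,z_N$ tail equivalent to $z$, with large and widely spaced offsets. Then the words $wz_i$, for $|w|\leq N$ and $i\leq N$, are pairwise distinct and differ from all the $y'_j$. Put $q=[v_1z_1]\cdots[v_Nz_N]$. We have $\mu'q=0$ unless $v'_i=v_i$ for all $i\leq f'+1$, and in that case
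\[
\mu'q=[y'_1]\cdots[y'_{e'}]\,[u'z_{f'+1}]\,[v_{f'+2}z_{f'+2}]\cdots[v_Nz_N].
\]
The sequence of infinite words on the right determines $\mu'$. None of these sequences is a proper initial segment of another, because $v_Nz_N$ occurs only at the end. So \eqref{eq:separate} holds for $p=(\omega w_r^*)\cdots(\omega w_1^*)$, where $w_1,\dots,w_r$ are sufficiently long prefixes of the words in the sequence for $\mu$.

For $\Lv(A)$ the reduced monomials are just the $uv^*$. Here \eqref{eq:separate} holds with $q=va^Nb$ and $p=(ua^Nb)^*$, where $a\neq b$ and $N$ is large.

Property \eqref{eq:separate} passes to tensor products, which proves \eqref{it:sep}. It also shows that the reduced monomials of any one level are linearly independent. Refinement preserves $e$ and $f$, and takes place separately in $\Lv(A)$ and in $T$. This gives \eqref{it:split}.

For \eqref{it:local}, the reduction of a monomial of length at most $\ell$ depends only on the first $\ell$ letters of $z$. So do the equalities among the resulting words $y_i$, since each is a finite word followed by the part of $z$ after these $\ell$ letters. Refinement does not depend on $z$ at all. Hence the linear relations among the monomials of length at most $\ell$ are the same in $\Pu(z)$ and $\Pu(z')$. The relations in the factors determine the linear relations among the tensor products of such monomials.
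\end{proof}

\section{Finite presentability}
\label{secring}

In this section we realise $\Omega$, together with its shift, in the centre of a finitely presented algebra.

\begin{thm}
\label{th:ring}
There exist a finitely presented algebra $\R$, an automorphism $\sigma$ of $\R$, and a unital homomorphism $\beta$ from the Boolean ring of clopen subsets of $\Omega$ to the centre of $\R$, with the following properties. For $x\in\Omega$, write $\R_x$ for the quotient of $\R$ by the ideal generated by $\{\beta(E)\setsuchthat x\notin E\}$.
\begin{enumerate}
\item\label{it:sigma}
For every clopen $E\subseteq\Omega$ we have $\sigma(\beta(E))=\beta(t^{-1}E)$.
\item\label{it:simple}
Every $\R_x$ is simple.
\item\label{it:cont}
There is a number $\kappa$ such that, whenever $x,y\in\Omega$ are $\kappa^\ell$-close, the same polynomials of degree at most $\ell$ vanish in $\R_x$ and in $\R_y$.
\end{enumerate}
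\end{thm}

The algebra will contain three commuting elements, each of which pushes an unspecified bi-infinite word onto a pair of stacks. Infinitely many relations are needed to say that the three words coincide and belong to $\Omega$. We will derive these relations from finitely many by means of a machine.

\subsection{The machine}
\label{ssmachine}

Consider four \emph{input stacks} over $Y$, and finitely many \emph{auxiliary stacks} whose alphabets contain a letter $\#$. A \emph{configuration} assigns an infinite word to each stack. Its \emph{input} is the pair $(x,y)\in Y^\Z\times Y^\Z$ for which the input stacks hold $x^-,x^+,y^-,y^+$. Let $Z_0$ be the clopen set of configurations in which every auxiliary stack begins with $\#$. A \emph{move} is a partial bijection on configurations that replaces a specified prefix of each stack by a specified word.

By Lemma~\ref{le:shift}~\eqref{it:dec}, an algorithm reading its input letter by letter can detect that the input lies outside
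\[
\Delta=\{(x,x)\setsuchthat x\in\Omega\}.
\]
Auxiliary stacks can simulate a work tape and a finite control, with $\#$ as bottom marker and initial state. So there are finitely many moves with disjoint domains, and a clopen set $Z_{\mathrm{acc}}$, such that the run from any configuration in $Z_0$ visits $Z_{\mathrm{acc}}$ if and only if the input of that configuration is not in $\Delta$.

Add one more auxiliary stack, the \emph{history stack}. Its alphabet consists of $\#$, a letter $\dg$, and the names of the moves. Let every move push its own name onto this stack. The moves now have disjoint ranges too, so their union is a partial bijection $\tau$. Its range is disjoint from $Z_0$. Define the clopen set
\[
H=Z_{\mathrm{acc}}\cup\{\text{configurations neither in $Z_0$ nor in the range of $\tau$}\}.
\]
It contains every configuration whose history begins with $\dg$.

Let $\U$ be the tensor product of the Leavitt algebras of all these stacks. Being simple, it acts faithfully on the span of the configurations. We identify $\tau$ and its partial inverse $\tau^{-1}$ with elements of $\U$. For a clopen set $E$ we denote the projection onto $E$ by $\eps_E\in\U$. On a pair of input stacks, labelled $-$ and $+$, the shift is the invertible element $\sum_{a\in Y}a_-a_+^*$. We write $t$ for this element, and also for the simultaneous shift on both pairs.

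For $x\in\Omega$, let $\C(x)$ be the stack algebra obtained from $\U$ by replacing the four input factors by $\Pu(x^-),\Pu(x^+),\Pu(x^-),\Pu(x^+)$. This is allowed by Lemma~\ref{le:shift}~\eqref{it:aper}. Let $S$ be the product of the four elements $s$ and all the elements $\#$. Let $\bar S$ be the product of the four elements $\omega$ and all the $\#^*$, so that $\bar SS=1$. Define
\begin{align*}
\Gamma_0&=\{1,\ \tau,\ \tau^{-1},\ t\eps_{Z_0},\ t^{-1}\eps_{Z_0}\},\\
\Gamma&=\Gamma_0\cup\{\dg\eps_H\}\cup\{\dg u\dg^*\setsuchthat u\text{ a constant generator}\},\\
J(x)&=\{c\in\C(x)\setsuchthat \eps_H\tau^mc=0\text{ for all }m\in\Z\}.
\end{align*}
We regard $\Gamma$ as a fixed finite set of polynomials, independent of $x$.

\begin{lem}
\label{le:machine}
There is a number $\kappa_0$ such that the following hold for all $x\in\Omega$.
\begin{enumerate}
\item\label{it:sound}
For every product $g$ of elements of $\Gamma$ we have $\dg^*gS=0$ in $\C(x)$.
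\item\label{it:complete}
Every $c\in J(x)$ of degree at most $\ell$ is equal in $\C(x)$ to a sum of polynomials $gSc'$ of degree at most $\kappa_0\ell$, where each $g$ is a product of elements of $\Gamma_0$.
\end{enumerate}
\end{lem}

\begin{proof}
For \eqref{it:sound}, consider the configurations that occur on runs starting in $Z_0$ with input in $\Delta$. They form a set that is closed under the partial bijections in $\Gamma_0$ and disjoint from $H$. So if $g'$ is a product of elements of $\Gamma_0$, then the clopen set $E=g'^{-1}(H)$ contains no configuration in $Z_0$ with input $(x,x)$. By \eqref{eq:prefix} this gives $\eps_ES=0$, and hence $\eps_Hg'S=g'\eps_ES=0$. Since $\dg^*=\dg^*\eps_H$, every $\dg^*g$ has a right factor of the form $\eps_Hg'$, and \eqref{it:sound} follows.

For \eqref{it:complete}, write $c$ as a sum of tensor products of reduced monomials of length at most $\ell$. The \emph{type} of such a product is the set of input stacks on which the monomial begins with some $[y]$. By Lemma~\ref{le:stack}~\eqref{it:split}, the types give a direct decomposition of $\C(x)$ as a left $\U$-module. So we may assume that $c$ has a single type. On the stacks outside this type, refine the monomials so that the word $u$ in \eqref{eq:reduced} has length exactly $\ell$. Collecting terms, we obtain
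\[
c=\sum_w wc_w,\qquad c_w\neq0,
\]
where each \emph{head} $w$ is a product of one element $[y]$ for each stack in the type, and one word of length $\ell$ for each other stack. On the latter stacks, $c_w$ involves only the spaces $v^*T$, where $T=\F$ for an auxiliary stack. All degrees are $O(\ell)$, and the offsets of the words $y$ lie between $-\ell$ and $\ell$.

Let $Z(w)$ be the set of configurations that have the infinite words and the prefixes prescribed by $w$. These sets are closed and pairwise disjoint. We claim that
\begin{equation}
\label{eq:avoid}
\tau^m(Z(w))\cap H=\emptyset\quad\text{for all }m\in\Z.
\end{equation}
Otherwise some $\zeta\in Z(w)$ lies in the clopen set $E=\tau^{-m}(H)$, and we have $\eps_Ec=\tau^{-m}\eps_H\tau^mc=0$. Let $u$ be a product of sufficiently long prefixes of the stacks of $\zeta$. Then $u^*=u^*\eps_E$, and $u^*$ annihilates the other heads, so $u^*wc_w=0$. Multiplying by $\omega$ on each stack in the type gives $v^*c_w=0$, where $v$ is a product of words on the other stacks. By Lemma~\ref{le:stack}~\eqref{it:split} this forces $c_w=0$, a contradiction.

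Choose a configuration in $Z(w)$ in which the history word of $w$ is followed by $\dg$. Each application of $\tau^{-1}$ removes the name of a move from the history. So after $m\leq\ell$ steps we arrive outside the range of $\tau$. By \eqref{eq:avoid} we are then in $Z_0$. Thus the history word of $w$ begins with $m$ names followed by $\#$. It follows that the backward run from \emph{every} $\zeta\in Z(w)$ is finite. By \eqref{eq:avoid} it ends in $Z_0$, so it undoes the same $m$ moves. The input of $\tau^{-m}(\zeta)$ is in $\Delta$, since otherwise the forward run would visit $Z_{\mathrm{acc}}$, contrary to \eqref{eq:avoid}.

Suppose that some input stack is outside the type. Varying $\zeta$ on this stack alone gives two inputs in $\Delta$ that differ on exactly one of the four stacks, which is impossible. So all four input stacks belong to the type. Therefore all $\tau^{-m}(\zeta)$ have the same input $(y,y)$, where $y\in\Omega$ and $y^\pm$ is tail equivalent to $x^\pm$. By Lemma~\ref{le:shift}~\eqref{it:tail} we have $y=t^nx$. The offset of $y^+$ is $-n$, and a move changes offsets by a bounded amount, so $|n|=O(\ell)$.

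We have shown that $\tau^{-m}w\in t^nS\,\C(x)$. Hence
\[
wc_w=\tau^m\tau^{-m}wc_w=\tau^m\,t^nS\cdot\bar St^{-n}\tau^{-m}wc_w.
\]
Since $t^nS=(t^{\pm1}\eps_{Z_0})^{|n|}S$, this has the required form. Its degree is $O(\ell)$, and all implied constants depend only on the machine.
\end{proof}

\subsection{The presentation}

Now take \emph{three} pairs of input stacks, and the same auxiliary stacks as before. For $\nu\in\{1,2,3\}$, \emph{machine $\nu$} is the above machine acting on the auxiliary stacks and the two pairs other than pair $\nu$. We write $S_\nu$, $\Gamma_\nu$, $\C_\nu(x)$, $J_\nu(x)$ for the corresponding copies of $S$, $\Gamma$, $\C(x)$, $J(x)$. Add an \emph{instruction stack} with alphabet
\[
I=I_1\sqcup I_2\sqcup I_3\sqcup\{\stp\},
\]
where $a\mapsto g_a$ is a bijection from $I_\nu$ to $\Gamma_\nu$.

The generators of $\R$ are the letters $a,a^*$ of all stacks, elements $s,\omega$ for each input stack, and three further elements $W_1,W_2,W_3$. There are finitely many relations:
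\begin{itemize}
\item[(R1)]
generators of different stacks commute, \eqref{eq:leavitt} holds on each stack, and \eqref{eq:omega} holds on each input stack;
\item[(R2)]
$W_\nu$ commutes with the generators of pair $\nu$;
\item[(R3)]
$W_\nu\stp=\dg^*$, $W_\nu a=W_\nu g_a$ for $a\in I_\nu$, and $W_\nu a=0$ for all other $a\in I$;
\item[(R4)]
$W_\nu S_\nu=0$.
\end{itemize}
Instruction letters commute with all $g_a$. Hence for $a_1,\dots,a_m\in I_\nu$ we have
\begin{equation}
\label{eq:eval}
W_\nu a_1\cdots a_m=W_\nu g_{a_m}\cdots g_{a_1},\qquad
W_\nu a_1\cdots a_m\stp=\dg^*g_{a_m}\cdots g_{a_1}.
\end{equation}
They also commute with $S_\nu$. So (R4) implies, for every product $g$ of elements of $\Gamma_\nu$,
\begin{equation}
\label{eq:WgS}
W_\nu gS_\nu=0,\qquad \dg^*gS_\nu=0.
\end{equation}

\subsection{The centre and the shift}

For pair $\mu$ write $s^\mu=s_-s_+$ and $\omega^\mu=\omega_-\omega_+$. For clopen $E\subseteq Y^\Z$ let $\eps^\mu_E$ be the corresponding projection on that pair. Let $\{\mu,\mu',\nu\}=\{1,2,3\}$. We first show that for clopen $E,E'\subseteq Y^\Z$
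\begin{equation}
\label{eq:diag}
\eps_E^\mu\eps_{E'}^{\mu'}s^\mu s^{\mu'}=0\quad\text{if }(E\times E')\cap\Delta=\emptyset.
\end{equation}
Taking $g=\dg\eps_H\tau^m$ in \eqref{eq:WgS} gives $\eps_H\tau^mS_\nu=0$, so the projection onto $\tau^{-m}(H)$ annihilates $S_\nu$. The configurations in $Z_0$ with input in $E\times E'$ are all accepted. By compactness they are covered by finitely many sets $\tau^{-m}(H)$. Hence $\eps_E^\mu\eps_{E'}^{\mu'}S_\nu=0$, and multiplying by the elements $\#^*$ gives \eqref{eq:diag}.

Applying \eqref{eq:diag} to $E$ and its complement, in both orders, yields $\eps^\mu_Es^\mu s^{\mu'}=\eps^{\mu'}_Es^\mu s^{\mu'}$. Multiply on the left by $\omega^{\mu'}$, and then by $\omega^\mu$. We find that
\[
\beta(E)=\omega^\mu\eps^\mu_Es^\mu
\]
is independent of $\mu$, and that
\begin{equation}
\label{eq:eigen}
\eps_E^\mu s^\mu=s^\mu\beta(E).
\end{equation}
Every generator of $\R$ commutes with all the generators of at least one pair, so $\beta(E)$ is central. The map $\beta$ is additive and unital, and it is multiplicative by \eqref{eq:eigen}. By \eqref{eq:diag} it vanishes on sets disjoint from $\Omega$. So it induces a homomorphism on the clopen subsets of $\Omega$.

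Let $\beta_a=\beta(\{x\setsuchthat x_0=a\})$ for $a\in Y$. Define $\sigma$ on each pair by
\[
\sigma(s_+)=\sum_{a\in Y}a_+^*s_+,\qquad \sigma(s_-)=\sum_{a\in Y}\beta_a\,a_-s_-,
\]
and let it fix all other generators. It respects (R1) and (R2), because the $\beta_a$ are central with sum $1$ and $\omega\sum_aa^*=\omega$. It respects (R3), which involves no $s$. By \eqref{eq:eigen} we have $a_+^*s_+=\beta_aa_+^*s_+$, and so $\sigma(s^\mu)=ts^\mu$. Thus $\sigma(S_\nu)=t\eps_{Z_0}S_\nu$, and (R4) is respected by \eqref{eq:WgS}. Hence $\sigma$ is an endomorphism.

Interchanging $+$ and $-$ gives an endomorphism with $s^\mu\mapsto t^{-1}s^\mu$. Since $s_\pm=\omega_\mp s^\mu$, it is inverse to $\sigma$. Finally $\omega^\mu t=\omega^\mu$, so
\[
\sigma(\beta(E))=\omega^\mu\eps^\mu_Ets^\mu=\omega^\mu t\,\eps^\mu_{t^{-1}E}\,s^\mu=\beta(t^{-1}E).
\]
This proves Theorem~\ref{th:ring}~\eqref{it:sigma}.

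\subsection{The simple quotients}

Fix $x\in\Omega$. Let $\B(x)$ be the stack algebra with factors $\Pu(x^-)$ and $\Pu(x^+)$ for each of the three pairs, and a Leavitt algebra for each auxiliary stack. Put $\D(x)=\B(x)\otimes\Lv(I)$. By \eqref{eq:eigen}, the relations \eqref{eq:prefix} for $x^\pm$ hold in $\R_x$. So there is a natural homomorphism $\D(x)\to\R_x$.

To see that $\R_x\neq0$, let $V$ be the span of the infinite words over $I$ that contain $\stp$ infinitely often. Let $\D(x)$ act on $\B(x)\otimes V$, with $\B(x)$ acting by left multiplication. For $a_1,\dots,a_m\in I\setminus\{\stp\}$ put
\[
W_\nu(c\otimes a_1\cdots a_m\stp z)=
\begin{cases}
\dg^*g_{a_m}\cdots g_{a_1}c\otimes z&\text{if }a_1,\dots,a_m\in I_\nu,\\
0&\text{otherwise.}
\end{cases}
\]
Relations (R1)--(R3) are immediate, and (R4) is Lemma~\ref{le:machine}~\eqref{it:sound}. The element $\beta(E)$ acts as $0$ when $x\notin E$. So we have a non-zero $\R_x$-module. As $\D(x)$ is simple, we may now regard it as a subalgebra of $\R_x$.

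Call the generators $W_1,W_2,W_3,\stp^*$ \emph{readers}. Let $\pP(\ell,d)$ be the space of polynomials of degree at most $\ell$ with at most $d$ occurrences of readers in each monomial.

\begin{claim}
There is a number $\kappa_1$ such that for all $x\in\Omega$ and $r\in\pP(\ell,d)$ one of the following holds:
\begin{itemize}
\item[(a)]
for some $q\in\D(x)$, the product $rq$ in $\R_x$ is a non-zero element of $\D(x)$;
\item[(b)]
$r=0$ in $\R_y$ for every $y\in\Omega$ that is $\kappa_1^d\ell$-close to $x$.
\end{itemize}
\end{claim}

\begin{proof}
If $r$ involves no $W_\nu$, the claim follows from Lemma~\ref{le:stack}~\eqref{it:local}, even with $\ell$ in place of $\kappa_1^d\ell$. This covers $d=0$. Let $d\geq1$ and use induction on $d$. We take $\kappa_1$ to exceed the finitely many constant factors that occur below.

With $v$ ranging over words in $I\setminus\{\stp\}$, we have
\[
r=\sum_{|v|<\ell}(rv\stp)(v\stp)^*+\sum_{|v|=\ell}(rv)v^*.
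\]
So it suffices to prove that each of these $rv\stp$ and $rv$ satisfies (a) or (b), with the same bound $\kappa_1^d\ell$.

In each monomial, take the unstarred instruction letters in order from left to right, and move each to the left using (R1) and (R3). A letter travels until it meets a starred instruction letter or some $W_\nu$, if there is one. There it is absorbed, or it annihilates the monomial. This process creates no readers and multiplies the degree by at most a constant.

In a monomial of $rv\stp$ that still contains a reader, the final $\stp$ either removes a reader or annihilates the monomial. So $rv\stp$ equals an element of $\pP(\kappa_1\ell,d-1)$, and the induction hypothesis applies.

Now let $|v|=\ell$. The letters of $v$ use up all starred instruction letters to the right of the last surviving $W_\nu$, or all of them if no $W_\nu$ survives. Using (R2) we obtain an equality in $\R$ of the form
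\begin{equation}
\label{eq:normal}
rv=r_0+\sum_{i=1}^n r_iW_{\nu_i}c_i.
\end{equation}
Here all degrees are $O(\ell)$. The polynomial $r_0$ involves no $W_\nu$ and no starred instruction letter. For $i\geq1$ we have $r_i\in\pP(\kappa_1\ell,d-1)$, and $c_i$ is a polynomial in the generators of $\C_{\nu_i}(x)$.

Suppose that a sum $c$ of some of the $c_i$ with $\nu_i=\nu$ lies in $J_\nu(x)$. Lemma~\ref{le:machine}~\eqref{it:complete} expresses $c$ as a sum of terms $gS_\nu c'$. By Lemma~\ref{le:stack}~\eqref{it:local}, this equality also holds in $\C_\nu(y)$ for all $y$ that are $\kappa_1\ell$-close to $x$. By \eqref{eq:WgS} we get $W_\nu c=0$ in all these $\R_y$. So we may eliminate terms from \eqref{eq:normal}, replacing the $r_i$ by sums of them, until for each $\nu$ the $c_i$ with $\nu_i=\nu$ are linearly independent modulo $J_\nu(x)$. Equation \eqref{eq:normal} remains valid in all these $\R_y$, including $\R_x$.

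Apply the induction hypothesis to $r_1,\dots,r_n$. If they all satisfy (b), then $rv=r_0$ in $\R_y$ whenever $y$ is $\kappa_1^d\ell$-close to $x$. We are then done by the first sentence of the proof. So assume that $0\neq r_1q\in\D(x)$ for some $q\in\D(x)$, and put $\nu=\nu_1$.

The map $c\mapsto(\eps_H\tau^mc)_{m\in\Z}$ is injective on the span of the $c_i$ with $\nu_i=\nu$. Hence the coordinate functional of $c_1$ is a finite sum of linear functionals of the components $\eps_H\tau^mc$. By Lemma~\ref{le:stack}~\eqref{it:sep} there are integers $m_\alpha$, monomials $p_\alpha$ in the constant generators of $\C_\nu(x)$, and elements $q_\alpha\in\C_\nu(x)$, such that
\[
\sum_\alpha p_\alpha\eps_H\tau^{m_\alpha}c_iq_\alpha=\delta_{i1}\qquad\text{whenever }\nu_i=\nu.
\]
Now $p_\alpha\eps_H\tau^{m_\alpha}=\dg^*(\dg p_\alpha\dg^*)(\dg\eps_H)\tau^{m_\alpha}$. By \eqref{eq:eval} this equals $W_\nu w_\alpha\stp$ for a word $w_\alpha$ over $I_\nu$. Since $1\in\Gamma$, we can take $w_\alpha$ non-empty and as long as we like. Put $q'=\sum_\alpha w_\alpha\stp q_\alpha$. Then $W_{\nu_i}c_iq'=\delta_{i1}$ for all $i$, where the case $\nu_i\neq\nu$ follows from (R3). Therefore
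\[
rvq'q=r_0q'q+r_1q\in\D(x).
\]
Grade $\D(x)$ by giving weight $1$ to the instruction letters, $-1$ to the starred ones, and $0$ to all other generators. If the $w_\alpha$ are long enough, every component of $r_0q'q$ has greater weight than every component of $r_1q$. So the sum is non-zero, and (a) holds.
\end{proof}

If $r\neq0$ in $\R_x$, then (a) holds. Since $\D(x)$ is simple, $r$ generates the unit ideal. This proves Theorem~\ref{th:ring}~\eqref{it:simple}. If $r=0$ in $\R_x$, then (b) holds. We may take $d=\ell$, and $\kappa_1^\ell\ell\leq(2\kappa_1)^\ell$. So \eqref{it:cont} holds with $\kappa=2\kappa_1$, and the proof of Theorem~\ref{th:ring} is complete. \qed

\section{From rings to groups}
\label{secst}

Let $\K$ be a ring and $n\geq5$. The \emph{Steinberg group} $\St_n(\K)$ has generators $X_{ij}(r)$, for $r\in\K$ and distinct $i,j\leq n$, and relations
\begin{align*}
X_{ij}(r)X_{ij}(r')&=X_{ij}(r+r'),\\
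[X_{ij}(r),X_{jl}(r')]&=X_{il}(rr')&&(i\neq l),\\
[X_{ij}(r),X_{lm}(r')]&=1&&(j\neq l,\ i\neq m).
\end{align*}
It maps onto the group $\El_n(\K)$ generated by the elementary matrices. We call the image $\bar g$ of $g$ its \emph{matrix}. The relations show that $\St_n(\K)$ is perfect and that $\St_n(\K\times\K')=\St_n(\K)\times\St_n(\K')$. For an ideal $J$, the group $\St_n(\K/J)$ is obtained by killing all $X_{ij}(r)$ with $r\in J$. We will often use Gr\"un's lemma: in a perfect group, an element that is central modulo the centre is central.

\begin{thm}
\label{th:known}
Let $\K$ be a ring and $n\geq5$.
\begin{enumerate}
\item\label{it:KM}
If $\K$ is finitely presented, then so is $\St_n(\K)$ \cite[Theorem 3]{KM}.
\item\label{it:EJ}
If $\K$ is finitely generated, then $\St_n(\K)$ has property $(T)$ \cite[Section 6]{EJ}.
\item\label{it:closed}
Every central extension of $\St_n(\K)$ splits (Kervaire, Steinberg; see \cite[proof of Theorem 5.10]{Milnor}).
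\item\label{it:morita}
The natural map $\St_n(M_m(\K))\to\St_{nm}(\K)$ is an isomorphism (by repeated application of \cite[Proposition 1]{Vo}).
\end{enumerate}
\end{thm}

The next lemma controls the normal subgroups. Its first part adapts van der Kallen's method of lifting transvections \cite{vdK}.

\begin{lem}
\label{le:st}
Let $\K=\K_0\otimes\Lv(\{0,1\})$ for an algebra $\K_0$.
\begin{enumerate}
\item\label{it:central}
The kernel of $\St_5(\K)\to\El_5(\K)$ is central. Consequently $g\in\St_5(\K)$ is central if and only if $\bar g$ is central in $\El_5(\K)$.
\item\label{it:quasi}
If $\K_0$ is simple, then every proper normal subgroup of $\St_5(\K)$ is central.
\end{enumerate}
\end{lem}

\begin{proof}
For $m=2^h$, the map $r\mapsto(u^*rv)_{u,v}$, with $u,v$ ranging over the binary words of length $h$, is an isomorphism $\K\to M_m(\K)$. For fixed $r$, the number of non-zero entries in a row or column is bounded independently of $h$, as one sees on the elements $r_0\otimes u_0v_0^*$. Using Theorem~\ref{th:known}~\eqref{it:morita} we identify $\St_5(\K)$ with $\St_{5m}(\K)$. The $5m$ indices fall into five \emph{groups} of size $m$.

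For a column $u$ and a row $v$ of length $5m$, call an index $l$ \emph{free} if $u_l=v_l=0$. In that case put
\[
X_{*l}(u)=\prod_{i\neq l}X_{il}(u_i),\qquad X_{l*}(v)=\prod_{j\neq l}X_{lj}(v_j).
\]
If $g$ is a product of generators not involving $l$, the relations give
\begin{equation}
\label{eq:conj}
gX_{*l}(u)g^{-1}=X_{*l}(\bar gu),\qquad gX_{l*}(v)g^{-1}=X_{l*}(v\bar g^{-1}).
\end{equation}
If $vu=0$, then $T_l=[X_{*l}(u),X_{l*}(v)]$ has matrix $1+uv$. Let $l'$ be another free index. By \eqref{eq:conj}, applied with the index $l'$, the element $T_l$ commutes with $X_{ll'}(1)$ and $X_{l'l}(1)$. On the other hand, since the characteristic is $2$, the product $X_{ll'}(1)X_{l'l}(1)X_{ll'}(1)$ conjugates $T_l$ to $T_{l'}$. So $T(u,v)=T_l$ does not depend on the free index $l$.

Let $g=g_p\cdots g_1$ be a product of generators of $\St_5(\K)$ with $\bar g=1$. Choose $m$ so large that every row and column of the matrices of $(g_q\cdots g_1)^{\pm1}$, for $0\leq q\leq p$, has fewer than $m/2$ non-zero entries. A generator of $\St_{5m}(\K)$ has the form $T(u,v)$, where $u$ and $v$ each have at most one non-zero entry. Conjugate it successively by $g_1,\dots,g_p$. At every step the current pair has a free index in a group of indices not involved in the next $g_q$. Hence \eqref{eq:conj} applies at every step, and
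\[
gT(u,v)g^{-1}=T(\bar gu,v\bar g^{-1})=T(u,v).
\]
So $g$ is central. The second assertion of \eqref{it:central} follows by Gr\"un's lemma.

For \eqref{it:quasi}, note that $\K$ is simple by Lemma~\ref{le:stack}~\eqref{it:sep}. Let $N$ be a non-central normal subgroup. By \eqref{it:central}, its image $\bar N$ in $\El_5(\K)=\El_{5m}(\K)$ contains a non-central matrix $\bar g$. Choose an elementary $5m\times5m$ matrix $e$ with $b=[\bar g,e]\neq1$. The non-zero entries of $b-1$ involve a set of indices whose size is bounded independently of $m$. So for large $m$ there are distinct indices $l,l'$ outside this set. Let $r=(b-1)_{ij}\neq0$. In terms of the matrix units $e_{ij}$,
\[
[\,1+e_{l'i},\,[b,1+e_{jl}]\,]=1+re_{l'l}\in\bar N.
\]
As $\K$ is simple, the Steinberg relations now show that $\bar N$ contains all elementary matrices. Thus $N$ and the centre together generate the perfect group $\St_5(\K)$, and so $N=\St_5(\K)$.
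\end{proof}

\section{Hopficity}
\label{sechopf}

Let $\R$ be as in Theorem~\ref{th:ring}. Put $\Q=\R\otimes\Lv(\{0,1\})$ and $\Q_x=\R_x\otimes\Lv(\{0,1\})$. A polynomial of degree at most $\ell$ in the generators of $\Q$ can be written as $\sum r_\alpha\otimes l_\alpha$, with the $l_\alpha$ linearly independent and the $r_\alpha$ of degree at most $\ell$. So Theorem~\ref{th:ring}~\eqref{it:cont} holds for the algebras $\Q_x$ as well. Define
\[
\G_i=\St_5(\beta(\Omega_i)\Q)\qquad(i=1,\dots,k).
\]
The ring $\beta(\Omega_i)\Q\cong\Q/(1-\beta(\Omega_i))$ is finitely presented. By Theorem~\ref{th:known}, the group $\G_i$ is finitely presented and has property $(T)$.

\subsection{Products containing every factor}

By \eqref{eq:compress} and Theorem~\ref{th:ring}~\eqref{it:sigma},
\begin{equation}
\label{eq:absorb}
\beta(\Omega_+)\Q=\beta(t\Omega_+)\Q\times\beta(\{\xi\})\Q\cong\beta(\Omega_+)\Q\times\Q_\xi.
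\end{equation}
Applying $\St_5$ gives
\[
\G_1\times\dots\times\G_k\cong\G_1\times\dots\times\G_k\times\St_5(\Q_\xi).
\]
The last factor is non-trivial, since $\Q_\xi\neq0$. So $\G_1\times\dots\times\G_k$ is not hopfian, and neither is any group having it as a direct factor.

\subsection{Products omitting a factor}

Let $\G=\G_1^{m_1}\times\dots\times\G_k^{m_k}$. Then $\G=\St_5(\K)$ for $\K=\prod_i(\beta(\Omega_i)\Q)^{m_i}$, and Lemma~\ref{le:st}~\eqref{it:central} applies to $\K$. Let $\Omega'$ be the disjoint union of $m_i$ copies of $\Omega_i$, for $i=1,\dots,k$. Clopen sets $E\subseteq\Omega'$ give central idempotents $\beta(E)$ of $\K$, and points $x\in\Omega'$ give quotients $\Q_x$ of $\K$. Two points of $\Omega'$ are \emph{$\ell$-close} if they lie in the same copy and are $\ell$-close there.

As generators of $\G$ we take the elements $X_{ij}(er)$, where $e$ is the identity of one of the displayed direct factors of $\K$, and $r$ is $1$ or a generator of $\Q$. Let $B(\ell)$ be the set of elements of word length at most $\ell$. For $x\in\Omega'$ let $N_x$ be the preimage in $\G$ of the centre of $\St_5(\Q_x)$.

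\begin{lem}
\label{le:max}
The subgroups $N_x$ have the following properties.
\begin{enumerate}
\item\label{it:all}
The map $x\mapsto N_x$ is a bijection from $\Omega'$ to the set of maximal normal subgroups of $\G$.
\item\label{it:ball}
There is a number $\kappa_2$ such that $N_x\cap B(\ell)=N_y\cap B(\ell)$ whenever $x$ and $y$ are $\kappa_2^\ell$-close.
\item\label{it:dense}
If $g\in N_x$ for a dense set of points $x\in\Omega'$, then $g$ is central in $\G$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $N_x$ is a maximal normal subgroup by Lemma~\ref{le:st}~\eqref{it:quasi}. They are distinct because
\begin{equation}
\label{eq:detect}
X_{12}(1-\beta(E))\in N_x\iff x\in E.
\end{equation}
Conversely, consider a simple quotient of $\G$. It is non-abelian since $\G$ is perfect. A partition of $\Omega'$ into finitely many clopen sets $E$ decomposes $\G$ as the direct product of the groups $\St_5(\beta(E)\K)$. Exactly one of these has non-trivial image in the quotient. So the sets $E$ for which the image is non-trivial form an ultrafilter of clopen sets. This ultrafilter consists of the clopen neighbourhoods of some point $x$. The quotient map therefore factors through $\St_5(\Q_x)$, and its kernel is $N_x$. This proves \eqref{it:all}.

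By Lemma~\ref{le:st}~\eqref{it:central}, we have $g\in N_x$ if and only if $\bar g$ commutes over $\Q_x$ with the matrices of all the generators. For $g\in B(\ell)$, and $x$ in a given copy of some $\Omega_i$, this says that certain polynomials of degree at most $\ell+1$ vanish in $\Q_x$. So \eqref{it:ball} follows from Theorem~\ref{th:ring}~\eqref{it:cont}.

In the situation of \eqref{it:dense}, item \eqref{it:ball} shows that $g\in N_x$ for all $x$. An element of $\K$ that vanishes in $\Q_x$ is annihilated by $\beta(E)$ for some clopen neighbourhood $E$ of $x$. By compactness, an element that vanishes in every $\Q_x$ is zero. Hence $\bar g$ is central in $\El_5(\K)$, and $g$ is central by Lemma~\ref{le:st}~\eqref{it:central}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
It remains to show that $\G$ is hopfian if $m_i=0$ for some $i$. Let $\varphi\colon\G\to\G$ be an epimorphism. By Lemma~\ref{le:max}~\eqref{it:all}, the rule
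\[
N_{f(x)}=\varphi^{-1}(N_x)
\]
defines an injection $f\colon\Omega'\to\Omega'$. Its image is $\{y\setsuchthat\ker\varphi\leq N_y\}$.

Define the \emph{height} $h(x)$ of $x\in\Omega'$ to be the least $\ell\geq1$ such that $N_x\cap B(\ell)$ is contained in no $N_y$ with $y\neq x$. Put $h(x)=\infty$ if there is no such $\ell$. Let $F_j$ be the finite set of all copies in $\Omega'$ of the points $t^n\xi$ with $0\leq n<n_j$. We need three estimates.

First, there is an integer $\kappa_3$ such that
\begin{equation}
\label{eq:upper}
h(x)\leq\kappa_3^{n_j}\quad\text{for all }x\in F_j.
\end{equation}
Indeed, $t^n\xi$ is determined in $\Omega$ by its entries on $[-n-1,n+1)$. So $\beta(\{t^n\xi\})$ is represented by a monomial $r$ of degree $O(n+1)$. Repeated use of the relation $X_{il}(r'r'')=[X_{ij}(r'),X_{jl}(r'')]$ shows that $X_{12}(er)$ has word length at most $4^{\deg r}$. Now apply \eqref{eq:detect} with $E=\{x\}$.

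Second, for $j\geq 1$, Lemmas~\ref{le:shift}~\eqref{it:close} and~\ref{le:max}~\eqref{it:ball} give
\begin{equation}
\label{eq:lower}
h(x)>\ell\quad\text{whenever }x\notin F_j\text{ and }\kappa_2^\ell\leq n_j/4.
\end{equation}

Third, there is an integer $\kappa_4$ such that
\begin{equation}
\label{eq:lip}
h(f(x))\leq\kappa_4h(x)\quad\text{for all }x\in\Omega'.
\end{equation}
To see this, note that $\ker\varphi$ is the normal closure of a finite set, because $\G$ is finitely presented. Choose $\kappa_4$ so that $B(\kappa_4)$ contains this set and a $\varphi$-preimage of each generator. Let $h(x)=\ell<\infty$, and suppose that $N_{f(x)}\cap B(\kappa_4\ell)\subseteq N_y$. Then $\ker\varphi\leq N_y$, so $y=f(x')$ for some $x'$. Applying $\varphi$ gives $N_x\cap B(\ell)\subseteq N_{x'}$. Hence $x'=x$ and $y=f(x)$, which proves \eqref{eq:lip}.

Now let $j$ be such that the block $[n_j,n_{j+1})$ has a colour $i$ with $m_i=0$. There are infinitely many such $j$, and for each of them
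\[
F_{j+1}=F_j.
\]
Put $\ell=\kappa_4\kappa_3^{n_j}$. If $j$ is large, the definition of $n_{j+1}$ ensures that $\kappa_2^\ell\leq n_{j+1}/4$. For $x\in F_j$, estimates \eqref{eq:upper} and \eqref{eq:lip} give $h(f(x))\leq\ell$. By \eqref{eq:lower} we conclude that $f(x)\in F_{j+1}=F_j$. Since $f$ is injective and $F_j$ is finite, $f(F_j)=F_j$.

The union of these sets $F_j$ is dense in $\Omega'$, and it lies in the image of $f$. By Lemma~\ref{le:max}~\eqref{it:dense}, $\ker\varphi$ is central. Thus $\varphi$ is a central extension of $\St_5(\K)$, and Theorem~\ref{th:known}~\eqref{it:closed} gives $\G\cong\G\times\ker\varphi$. As $\G$ is perfect and $\ker\varphi$ is abelian, $\ker\varphi$ is trivial.
\end{proof}

\subsection{Consequences}

\begin{cor}
\label{cor:pattern}
Let $\mathcal D$ be a non-empty family of subsets of $\{1,\dots,n\}$ that is closed under taking subsets. There exist finitely presented groups $\A_1,\dots,\A_n$ such that $\prod_{p\in D}\A_p$ is hopfian if and only if $D\in\mathcal D$.
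\end{cor}

\begin{proof}
List the members of $\mathcal D$ as $D_1,\dots,D_k$, with a repetition if necessary so that $k\geq2$. Let $\A_p$ be the product of those $\G_i$ for which $p\notin D_i$. The product $\prod_{p\in D}\A_p$ omits $\G_i$ if and only if $D\subseteq D_i$.
\end{proof}

\begin{cor}
\label{cor:rings}
In each of the varieties of groups, monoids, semigroups and rings there are finitely presented hopfian $\A$ and $\B$ such that $\A\times\B$ is not hopfian.
\end{cor}

\begin{proof}
Let $k=2$. The groups $\G_1,\G_2$ are also finitely presented as monoids and as semigroups, and they have the same endomorphisms in these varieties. For rings take $\beta(\Omega_1)\Q$ and $\beta(\Omega_2)\Q$. Their product is not hopfian by \eqref{eq:absorb}. A surjective endomorphism $\psi$ of $\beta(\Omega_i)\Q$ induces one of $\G_i$ that kills $X_{12}(r)$ for all $r\in\ker\psi$. Hence $\ker\psi=0$.
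\end{proof}

\begin{cor}
\label{cor:undec}
There is no algorithm which, given finite presentations of two hopfian groups, decides whether their direct product is hopfian.
\end{cor}

\begin{proof}
Let $k=2$, and let $\mathcal M$ be a Turing machine. In Section~\ref{ssmachine}, use a machine whose first move writes a code for $\mathcal M$ on an auxiliary stack. It then alternates between inspecting the input and simulating $\mathcal M$, and it also accepts if $\mathcal M$ halts. The alphabets can be chosen independently of $\mathcal M$. So the rings $\beta(\Omega_i)\Q$ are quotients of a fixed finitely generated free ring by computable finite sets of relators $\rho$. Adding the relators $X_{12}(\rho)$ to a fixed finite presentation of the Steinberg group of this free ring, we compute presentations for $\G_1$ and $\G_2$.

If $\mathcal M$ does not halt, then all of the above applies. So $\G_1$ and $\G_2$ are hopfian and their product is not. If $\mathcal M$ halts, every input is accepted. The proof of \eqref{eq:diag} then gives $s^\mu s^{\mu'}=0$. Hence $\R=0$, and both groups are trivial.
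\end{proof}

\section{Conclusion}

Finite presentability does not restore the preservation of hopficity under direct products, even in the presence of property $(T)$. Our construction leaves some related questions unanswered.

Corner \cite{Corner} also found a hopfian abelian group whose square is not hopfian. Our argument cannot give this, because the gaps that make a group hopfian persist in all its finite powers.

\begin{que}
Is there a finitely presented hopfian group $\G$ such that $\G\times\G$ is not hopfian?
\end{que}

Each of our groups has infinitely many quasisimple direct factors, all of them infinite. In particular, none of them is residually finite.

\begin{que}
Let $\A$ and $\B$ be finitely presented groups, with $\A$ hopfian and $\B$ residually finite. Is $\A\times\B$ hopfian?
\end{que}

Finally, one can ask for stronger finiteness conditions on the factors.

\begin{que}
Is the direct product of two hopfian groups with finite classifying spaces hopfian?
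\end{que}

\end{document}
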